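\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cW}{\mathcal W}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof. }}
\newcommand{\proofbox}{\hfill$\Box$\medskip}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}
\title{A characterization of full-wave invisibility}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Greenleaf, Kurylev, Lassas and Uhlmann proved that the coating obtained by blowing up a point hides active devices from solutions of the Helmholtz equation at all frequencies. We replace this sufficient condition by a necessary and sufficient one, in every dimension $n\ge2$, for measurable material parameters that are allowed to degenerate. A lossless medium is invisible at all frequencies if and only if it splits into a decoupled hidden part and a visible part which its harmonic coordinates carry onto empty space. It follows that every perfect coating is the push-forward of empty space by a locally bi-Lipschitz homeomorphism, and that none is isotropic. Invisibility at two low frequencies already forces this structure, and hence the cloaking of active devices at all frequencies. One frequency does not.

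A similar characterization holds over any simple Riemannian background. For Maxwell's equations we show that a coating is visible if its permittivity and permeability come from two different, comparable transformations. Combined with a recently announced solution of the smooth anisotropic Calder\'on problem, this classifies the smooth nonsingular invisible media, with no assumption that the two tensors are conformal.
\end{abstract}

\section{Introduction}

Cloaking by a singular change of variables was introduced for electrostatics in \cite{GLU} and for waves in \cite{Le,PSS}. Greenleaf, Kurylev, Lassas and Uhlmann \cite{GKLU} justified the construction at nonzero frequencies. Their main result for the Helmholtz equation, \cite[Theorem 3.5]{GKLU}, concerns the coating obtained by blowing up a point to a ball. A finite energy solution then splits into a solution of the background equation and a solution of a Neumann problem in the cloaked region. Consequently neither the region nor the sources in it can be detected, at any frequency. Later work treated other transformations and backgrounds \cite{We,HL}, the plane \cite{LZ}, and limits of regularized cloaks \cite{KOVW,Ng}. In all of these papers the cloak is a push-forward by assumption.

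The question considered here is which media are invisible when no such assumption is made. The equation is
\begin{equation}\label{helm}
\nabla\cdot\sigma\nabla u+k^2\rho u=\rho f\quad\hbox{in }\Omega\subset\R^n,\ n\ge2 .
\end{equation}
As in \cite{GKLU}, the parameters are real and independent of $k$. We assume only that $\sigma$ is a measurable nonnegative symmetric matrix, that $\rho$ is positive and integrable, and that the medium is empty space near $\p\Omega$. For singular parameters there may be several reasonable spaces of finite energy functions. We allow any space which is complete and obeys the chain rule.

The main result, Theorem \ref{main}, is that the following properties are equivalent: invisibility at all frequencies; invisibility on a set of frequencies of positive measure; equality of the forward responses of $n(n+1)/2$ plane waves at two low frequencies; and the existence of harmonic coordinates which push the visible part of the medium forward to empty space. When they hold, the rest of the medium is decoupled and the sources in it cannot be detected. Two frequencies cannot be replaced by one, and they must lie below the first resonance of the visible part.

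For coatings, that is, media whose visible part is an open set on which the parameters are locally elliptic, we prove that the harmonic coordinates are injective and locally bi-Lipschitz. Theorem \ref{coat} then describes all perfect coatings. Each is a push-forward of empty space with a compact null set removed. Conversely, any set of zero capacity may be blown up, in any uniformly elliptic background and with sources reaching the cloaking surface (Proposition \ref{direct}). This last statement contains the Helmholtz theorems of \cite{GKLU}, and its proof is their removable singularity argument. The necessity is the new part. It shows that no perfect coating is isotropic, and it gives the sharp integrability threshold for the wave speed.

Results in the direction of necessity have required conditions which cloaks violate. Data at all frequencies determine a smooth metric up to isometry \cite{BK,KKL}, and this has been extended to less regular spaces under curvature bounds \cite{AKKLT,HoL}. Two frequencies determine sufficiently smooth isotropic parameters \cite{Na}, whereas a single nonzero frequency does not determine a smooth anisotropic conductivity up to the natural gauge \cite{DEHKN}. Closest to Theorem \ref{main} is the theorem of Oksanen, Rakesh and Salo \cite{ORS}: a smooth nonsingular metric is flat if it has the Euclidean time domain response to $n(n+1)/2$ impulsive plane waves. We use their set of directions, but need only two frequencies, no regularity or ellipticity, and no relation between $\sigma$ and $\rho$. At frequency zero, the border between visibility and invisibility in the plane was studied in \cite{ALP}. For $n\ge3$, recent preprints prove uniqueness for smooth metrics \cite{O1} and nonuniqueness for bounded measurable scalar conductivities \cite{O2,CJLT}. In contrast with the latter, Corollary \ref{cor} shows that at two low frequencies the only invisible media with bounded measurable, uniformly elliptic parameters are the bi-Lipschitz push-forwards.

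The proof rests on a monotonicity formula, obtained by multiplying the phase of a wave by a constant while keeping its modulus. The use of the equality case in a variational principle goes back to Ambarzumyan's theorem. A related sign property of the dispersion of Bloch waves is known in homogenization \cite{COV}.

For Maxwell's equations, \cite{GKLU} assumes that $\e$ and $\mu$ are conformal, as does the uniqueness theorem of \cite{KLS}, and asks what happens otherwise. The natural nonconformal candidates for a cloak take $\e$ from one transformation and $\mu$ from another, since these are invisible to static fields. Theorem \ref{max} shows that they are visible to waves if the two transformations are comparable. With \cite{O1} this classifies the smooth nonsingular invisible media (Corollary \ref{maxcor}). That corollary is the only result here which depends on \cite{O1}. We do not classify arbitrary singular media for Maxwell's equations, and for the Helmholtz equation we prove necessity only over simple backgrounds.

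In \S2 we define the class of media. The main theorem is proved in \S3, where the key step is Proposition \ref{two}. Coatings are treated in \S4 and Maxwell's equations in \S5. In \S6 we replace empty space by a simple metric.

\section{Media and basic constructions}

Let $\Omega=B(0,R)$ and $U=\{R'<|x|<R\}$, with $0<R'<R$. Let $\sigma$ be a measurable nonnegative symmetric matrix function and $\rho\in L^1(\Omega)$ a positive function, with $(\sigma,\rho)=(I,1)$ on $U$. The last condition is arranged by enlarging the ball. A metric $g$ corresponds to $\sigma=|g|^{1/2}g^{-1}$, $\rho=|g|^{1/2}$. We write
\[
dm=\rho\,dx,\quad (u,v)=\int uv\,dm,\quad
\Gamma(u,v)=\rho^{-1}\sigma\nabla u\cdot\nabla v,\quad
\cE(u,v)=\int\Gamma(u,v)\,dm,
\]
and $\Gamma(u)=\Gamma(u,u)$, $\cE(u)=\cE(u,u)$. Gradients which differ by a field in $\ker\sigma$ are identified.

\begin{definition}
A \emph{medium} consists of $\sigma$, $\rho$, a dense subspace $\cH$ of the real space $L^2(\Omega,m)$, and a linear map $u\mapsto\nabla u$ from $\cH$ to measurable vector fields, such that:
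\begin{enumerate}
\item[(H1)] $\cE(u)+(u,u)$ is finite on $\cH$ and makes $\cH$ a Hilbert space.
\item[(H2)] If $u=(u_1,\dots,u_l)\in\cH^l$ and $\Phi\in C^1(\R^l)$ has bounded gradient, then $\Phi(u)\in\cH$ and $\nabla\Phi(u)=\sum_j\p_j\Phi(u)\nabla u_j$.
\item[(H3)] Elements of $\cH$ restrict to $H^1(U)$, with the usual gradient. A function in $H^1(U)$ vanishing near $|x|=R'$ belongs to $\cH$ when it and its gradient are extended by zero.
\end{enumerate}
We denote by $\cH_0$ the elements of $\cH$ with zero trace on $\p\Omega$.
\end{definition}

These are the usual properties of a strongly local Dirichlet form. By (H2), $\cH$ contains the constants and the products of its bounded elements. Approximating $t_+$ by $(t_+^2+\delta^2)^{1/2}-\delta$, we see that $u_+\in\cH$ and $\nabla u_+=1_{\{u>0\}}\nabla u$. Hence the truncations of $u$ lie in $\cH$ and converge to $u$. By (H3) we may cut off near $\p\Omega$, so $\cH_0$ is dense in $L^2(\Omega,m)$.

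\begin{definition}
A connected open set $N$, $U\subset N\subset\Omega$, is a \emph{regular region} if $\sigma^{\pm1},\rho^{\pm1}$ are locally bounded on $N$, elements of $\cH$ restrict to $H^1_{loc}(N)$ with the usual gradient, and every compactly supported function in $H^1(N)$ belongs to $\cH$ when it and its gradient are extended by zero.
\end{definition}

The single and double coatings of \cite{GKLU}, with the space $\cH=H^1(\Omega,|\tilde g|^{1/2}dx)$ used there, are media, and the exterior of the cloaking surface is a regular region. The definitions also allow sound hard linings, and matrices $\sigma$ which are singular on open sets.

If $F$ is a locally bi-Lipschitz homeomorphism between open sets, the push-forward of a pair $(\sigma_0,\rho_0)$ is
\[
F_*(\sigma_0,\rho_0)=\Big(\frac{DF\,\sigma_0\,DF^T}{|\det DF|},\ \frac{\rho_0}{|\det DF|}\Big)\circ F^{-1}.
\]
Composition with $F$ carries the forms $\cE$ and $(\cdot,\cdot)$ of this pair to those of $(\sigma_0,\rho_0)$. We write $F_*\sigma_0$ for the first component.

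\section{The Helmholtz equation}

\subsection{Finite energy solutions and the hidden region}

All forms are extended bilinearly to complex functions. For $z\in\mathbb C$ let
\[
Q_z(u,v)=\cE(u,v)-z(u,v),\qquad Q_z[u]=Q_z(u,\bar u).
\]

\begin{definition}
Let $f\in L^2(\Omega,m)$ and $z=k^2$. A function $u\in\cH$ is a \emph{finite energy solution} of (\ref{helm}) if $Q_z(u,v)+(f,v)=0$ for all $v\in\cH_0$. Its normal derivative on $\p\Omega$ is given by
\[
\langle\p_\nu u,v|_{\p\Omega}\rangle=Q_z(u,v)+(f,v),\quad v\in\cH .
\]
The set of Cauchy data $(u|_{\p\Omega},\p_\nu u)$ of such solutions is $\cC^k_f$. The medium is \emph{invisible at frequency $k$} if $\cC^k_0=\cC^{k,e}_0$.
\end{definition}

Here and below, the superscript $e$ refers to empty space, $(\sigma,\rho,\cH)=(I,1,H^1(\Omega))$. When no source is mentioned, $f=0$. Every medium has a largest part that is cut off from the boundary.

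\begin{lemma}\label{hidden}
Up to null sets, there is a largest set $D$ with $1_D\in\cH_0$ and $\cE(1_D)=0$. Let $V=\Omega\setminus D$. Then:

(i) If $u\in\cH$, then $1_Vu\in\cH$ and $\nabla(1_Vu)=1_V\nabla u$.

(ii) If $u\in\cH_0$ and $\cE(u)=0$, then $u=0$ a.e.\ on $V$.

(iii) Every regular region is contained in $V$, up to a null set.
\end{lemma}

\pf The family of such sets is closed under finite unions by the product rule, and under increasing unions by (H1). Take a member of maximal measure. The product rule gives (i) for bounded $u$, and truncation gives it in general. In (ii), the functions $u^2/(u^2+\delta)\in\cH_0$ have zero energy and tend to $1_{\{u\ne0\}}$ in $L^2$, so $\{u\neq0\}\subset D$. For (iii), $1_D$ is constant on a regular region and has zero trace. \proofbox

We call $D$ the \emph{hidden region} and $V$ the \emph{visible region}, and set $\cH^V=1_V\cH$, $\cH^V_0=1_V\cH_0$. By (i), equation (\ref{helm}) splits into independent problems on $V$ and $D$, and only the first affects the Cauchy data. Let $A$ be the self-adjoint operator in $L^2(V,m)$ defined by $\cE$ on $\cH_0^V$. By (ii), $\ker A=0$. The \emph{first resonance} of the medium is
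\[
\kappa=(\inf\operatorname{spec}A)^{1/2}\ge0 .
\]
For a nonsingular medium this is the lowest Dirichlet eigenfrequency.

\subsection{Plane waves at two frequencies}

In this subsection all functions are considered on $V$. If $0<k<\kappa$, then $Q_{k^2}$ is coercive on $\cH^V_0$. For a unit vector $\theta$ there is therefore a unique solution $u_{k,\theta}\in\cH^V$ with boundary value $e^{ik\theta\cdot x}$. Its \emph{forward response} is the real number
\[
a(k,\theta)=k^{-2}\langle\p_\nu u_{k,\theta},e^{-ik\theta\cdot x}\rangle=k^{-2}Q_{k^2}[u_{k,\theta}].
\]
If the medium is invisible at frequency $k$, then $u_{k,\theta}$ has the Cauchy data of the plane wave, and $a(k,\theta)=ik^{-1}\int_{\p\Omega}\theta\cdot\nu\,dS=0$.

\begin{proposition}\label{two}
Let $0<k_1<k_2<\kappa$ and $k_1R<\pi/2$. Then
\[
a(k_1,\theta)\ge a(k_2,\theta).
\]
If equality holds, there is a real $y\in\cH^V$ with boundary value $\theta\cdot x$ such that $\cE(y,v)=0$ for all $v\in\cH_0$, and $\Gamma(y)=1$ a.e.\ on $V$.
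\end{proposition}

\pf Write $u=u_{k_1,\theta}$ and $c=\cos(k_1R)>0$. First we show that $u$ has a well defined phase. The function $w=(c-\operatorname{Re}u)_+$ lies in $\cH_0^V$, and
\[
0=Q_{k_1^2}(\operatorname{Re}u,w)=-Q_{k_1^2}[w]-k_1^2c\int w\,dm .
\]
Neither term on the right is positive, so $w=0$. Thus $\operatorname{Re}u\ge c$.

Let $t=k_2/k_1>1$. On the half plane $\operatorname{Re}\zeta\ge c$, the functions $|\zeta|$, $\arg\zeta$ and $|\zeta|e^{it\arg\zeta}$ are restrictions of $C^1$ functions on $\mathbb C$ with bounded gradient. By (H2),
\[
r=|u|,\qquad \varphi=\arg u\in(-\pi/2,\pi/2),\qquad u'=re^{it\varphi}
\]
belong to $\cH^V$. On $\p\Omega$ we have $r=1$ and $\varphi=k_1\theta\cdot x$, so $u'-u_{k_2,\theta}\in\cH_0^V$. With $S=\int r^2(\Gamma(\varphi)-k_1^2)\,dm$, the chain rule gives
\[
Q_{k_1^2}[u]=\cE(r)+S,\qquad Q_{k_2^2}[u']=\cE(r)+t^2S .
\]
Since $u_{k_2,\theta}$ is a solution, $Q_{k_2^2}[u']=k_2^2a(k_2,\theta)+Q_{k_2^2}[u'-u_{k_2,\theta}]$. Eliminating $S$, we obtain
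\begin{equation}\label{mono}
k_2^2\big(a(k_1,\theta)-a(k_2,\theta)\big)=(t^2-1)\,\cE(r)+Q_{k_2^2}[u'-u_{k_2,\theta}] .
\end{equation}
Both terms on the right are nonnegative, which proves the inequality.

Next assume equality. Then $\cE(r-1)=0$, so $r=1$ by Lemma \ref{hidden}(ii), and $u=e^{i\varphi}$. For bounded real $v\in\cH_0^V$,
\[
0=Q_{k_1^2}(u,\bar uv)=\int(\Gamma(\varphi)-k_1^2)\,v\,dm+i\,\cE(\varphi,v).
\]
The imaginary part shows that $\cE(\varphi,\cdot)$ vanishes on $\cH_0$. In the real part, let $v$ run through a sequence with $|v|\le1$ converging a.e.\ to the sign of $\Gamma(\varphi)-k_1^2$. Such a sequence exists by density and truncation. We get $\Gamma(\varphi)=k_1^2$ a.e., and we take $y=\varphi/k_1$. \proofbox

\subsection{Characterization of invisible media}

\begin{definition}
A map $Y=(y_1,\dots,y_n)$ with real $y_j\in\cH^V$ is a system of \emph{flat coordinates} if $Y(x)=x$ on $U$, $\cE(y_j,v)=0$ for all $v\in\cH_0$, and
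\begin{equation}\label{flat}
\sigma\nabla y_i\cdot\nabla y_j=\rho\,\delta_{ij}\quad\hbox{a.e.\ on }V .
\end{equation}
\end{definition}

Let $\Theta$ consist of the $n(n+1)/2$ vectors $e_i$ and $(e_i+e_j)/\sqrt2$, $i<j$.

\begin{theorem}\label{main}
For any medium, the following statements are equivalent.
\begin{enumerate}
\item The medium is invisible at every frequency $k\ge0$.
\item It is invisible at every frequency in a set of positive Lebesgue measure.
\item There are $0<k_1<k_2<\kappa$, with $k_1R<\pi/2$, such that $a(k_1,\theta)=a(k_2,\theta)$ for all $\theta\in\Theta$.
\item It has flat coordinates $Y$.
\end{enumerate}
Moreover, in this case $Y$ pushes $m|_V$ forward to Lebesgue measure on $\Omega$, so that $Tu=1_V\,u\circ Y$ is an isometry of $L^2(\Omega,dx)$ into $L^2(\Omega,m)$. For all $k\ge0$ and $f\in L^2(\Omega,m)$, the set $\cC^k_f$ is either empty or equal to $\cC^{k,e}_{T^*f}$. In particular, no source supported in $D$ can be detected.
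\end{theorem}

\noindent{\bf Remarks.} (i) Statement 3 holds if the medium is invisible at $k_1$ and $k_2$. So passive invisibility at two low frequencies implies the cloaking of active devices at all frequencies.

(ii) By Proposition \ref{two}, statement 3 amounts to the single scalar equation $\sum_{\theta\in\Theta}a(k_1,\theta)=\sum_{\theta\in\Theta}a(k_2,\theta)$.

(iii) The set $\cC_f^k$ can be empty. For the single coating this happens when the interior Neumann problem has no solution.
\medskip

\pf Clearly 1 implies 2.

\emph{2 implies 3.} Let $h\in H^{1/2}(\p\Omega)$ be real, let $p\in\cH^V$ be the solution for $z=-1$ with trace $h$, and let $\mu_p$ be the spectral measure of $p$ for $A$. A function $u\in\cH^V$ with trace $h$ is a solution for the parameter $z$ exactly when $(A-z)(u-p)=(z+1)p$. In that case $\langle\p_\nu u,h\rangle=Q_z(u,p)$ equals
\[
\Lambda_h(z):=Q_{-1}[p]-(z+1)(p,p)-(z+1)^2\int\frac{d\mu_p(\lambda)}{\lambda-z}.
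\]
This function is holomorphic off $\operatorname{spec}A$. If a solution exists for a real $z_0\ge0$, then $p$ is in the range of $A-z_0$, so $\int|\lambda-z_0|^{-2}d\mu_p<\infty$. The formula is then valid at $z_0$, and by dominated convergence $\Lambda_h(z_0)$ is the nontangential limit of $\Lambda_h$ at $z_0$.

Discard the countably many Dirichlet eigenvalues of empty space. By statement 2, $\Lambda_h-\Lambda^e_h$ has nontangential limit zero on a set of positive measure. By the Luzin--Privalov uniqueness theorem, a holomorphic function in the upper half plane with this property vanishes identically. Hence
\begin{equation}\label{weyl}
\Lambda_h=\Lambda_h^e\quad\hbox{on }\mathbb C\setminus[0,\infty).
\end{equation}

Let $\lambda_1>0$ be the lowest Dirichlet eigenvalue of $-\Delta$ in $\Omega$. We claim that $\kappa^2\ge\lambda_1$. The solution with trace $1$ is $1_V+z(A-z)^{-1}1_V$, so
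\[
\Lambda_1(z)=-z\,m(V)-z^2\int\frac{d\mu_{1_V}(\lambda)}{\lambda-z}.
\]
By (\ref{weyl}) and Stieltjes inversion, $\mu_{1_V}$ has no mass in $(0,\lambda_1)$. It has none at $0$, as $\ker A=0$. The semigroup $e^{-sA}$ preserves positivity, by the Beurling--Deny criterion $\cE(|u|)\le\cE(u)$. Thus, for bounded real $v$ on $V$,
\[
(e^{-sA}v,v)\le\|v\|_\infty^2\,(e^{-sA}1_V,1_V)\le\|v\|_\infty^2\,m(V)\,e^{-s\lambda_1},\quad s>0 .
\]
The spectral measure of $v$ is therefore carried by $[\lambda_1,\infty)$. Bounded functions are dense, and the claim follows.

Now (\ref{weyl}) extends to $z=k^2<\lambda_1$. Adding it for $h=\cos(k\theta\cdot x)$ and $h=\sin(k\theta\cdot x)$ gives $a(k,\theta)=0$ for all small $k$ and all $\theta$.

\emph{3 implies 4.} Let $y_\theta$, $\theta\in\Theta$, be given by Proposition \ref{two}, and put $y_j=y_{e_j}$. The function $y_\theta-\theta\cdot Y$ lies in $\cH_0^V$ and is $\cE$-orthogonal to itself, so it vanishes. Thus $\Gamma(\theta\cdot Y)=1$ for $\theta\in\Theta$, and polarization gives (\ref{flat}). In $U$ the function $y_j$ is harmonic and $|\nabla y_j|=1$, so $0=\Delta|\nabla y_j|^2=2|\nabla^2y_j|^2$. Hence $y_j$ is affine on $U$. It equals $x_j$ on the sphere $\p\Omega$, and therefore on $U$.

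\emph{4 implies 1 and the last assertions.} For $\psi\in C_0^\infty(\R^n)$, (\ref{flat}) gives
\[
\int_V(\p_j\psi)(Y)\,dm=\cE(y_j,\psi(Y))=\int_{\p\Omega}\nu_j\psi\,dS=\int_\Omega\p_j\psi\,dx .
\]
So the finite signed measure $Y_*(m|_V)-dx|_\Omega$ on $\R^n$ has zero gradient, and is zero. Hence $T$ is an isometry. By (\ref{flat}), $\cE(T\phi)=\int_\Omega|\nabla\phi|^2dx$ for smooth $\phi$, so $T$ maps $H^1(\Omega)$ into $\cH$. Since $Y$ is the identity on $U$ and preserves measure, $Y(x)\notin U$ for a.e.\ $x\in V\setminus U$. Thus $T$ and $T^*$ leave functions unchanged on $U$.

For bounded $v\in\cH$ and $\psi\in C_0^\infty(\Omega)$ we have $\psi(Y)v\in\cH_0$, so
\[
0=\cE(y_j,\psi(Y)v)=(T\p_j\psi,v)+(T\psi,\Gamma(y_j,v)).
\]
Since $|\Gamma(y_j,v)|^2\le\Gamma(v)$, this identity extends to all $v\in\cH$. It says that $T^*v\in H^1(\Omega)$, with $\p_jT^*v=T^*\Gamma(y_j,v)$. For smooth $\phi$ we have $\cE(T\phi,v)=\sum_j(T\p_j\phi,\Gamma(y_j,v))$, and so, by density,
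\begin{equation}\label{inter}
Q_z(T\phi,v)=Q^e_z(\phi,T^*v),\qquad\phi\in H^1(\Omega),\ v\in\cH,\ z\in\mathbb C .
\end{equation}
By (\ref{inter}), $T$ takes solutions in empty space to solutions in the medium. Likewise $T^*$ takes solutions with source $f$ to solutions in empty space with source $T^*f$. Both preserve Cauchy data. This proves statement 1 and the inclusion $\cC^k_f\subset\cC^{k,e}_{T^*f}$. If $\cC^k_f$ is not empty, both sets are translates of $\cC^{k,e}_0$, so they coincide. Finally, $T^*f=0$ if $f$ is supported in $D$. \proofbox

\subsection{Two examples}

{\bf One frequency is not enough.} Fix $k>0$. Let $w\not\equiv1$ be smooth, equal to $1$ on $U$, and close to $1$ in $C^2$. Set $\sigma=w^2I$ and $\rho=w^2+k^{-2}w\Delta w>0$. Then $u$ is a solution at frequency $k$ if and only if $(\Delta+k^2)(wu)=0$, so the medium is invisible at $k$. This is the classical Liouville transformation, cf.\ \cite{AL}. By Corollary \ref{cor}(ii) below, the medium is not invisible at all frequencies.
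\medskip

\noindent{\bf The condition $k_2<\kappa$ is needed.} We use a Fabry--P\'erot layer, as in \cite{SLXHC}. Let $R=3$, $R'=2$, and fix $k_1>0$. On $B(0,1)$ take the push-forward of empty space in $B(0,2)$ by $x\mapsto x/2$. For $1<|x|<2$ let
\[
\sigma=|x|^{-1-n}xx^T,\qquad\rho=(2\pi/k_1)^2|x|^{1-n}.
\]
Let $\cH$ consist of the functions which are $H^1$ on $B(0,1)$ and on $U$, lie in $L^2(\mathbb S^{n-1};H^1(1,2))$ on the shell, and have matching traces. Along each radius of the shell the equation is $u''+(2\pi k/k_1)^2u=0$. If $k$ is a positive integer multiple of $k_1$, the value and the flux per unit solid angle are the same at both ends. Hence the medium is invisible at all of $k_1,2k_1,3k_1,\dots$. It has no flat coordinates, since the shell is visible and $\sigma$ has rank one there.

\section{Every perfect coating is a push-forward}

For general media the map $Y$ is only measurable. On a regular region it is a true change of variables. We use the theorem of \v Cernavski\u{\i} and V\"ais\"al\"a \cite{Va}. If a continuous map from a domain of $\R^n$ to $\R^n$ is open and has discrete fibers, then its branch set, where it is not a local homeomorphism, has topological dimension at most $n-2$. In particular, the complement of the branch set is dense and connected.

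\begin{proposition}\label{homeo}
Let a medium have flat coordinates $Y$, and let $N$ be a regular region. Then $Y|_N$ is a locally bi-Lipschitz homeomorphism onto $\Omega\setminus K$, for a compact set $K$. Its inverse $F$ satisfies $(\sigma,\rho)=F_*(I,1)$ on $N$.
\end{proposition}

\pf By (\ref{flat}), $Y$ is locally Lipschitz on $N$. Fix $x_0\in N$ and a ball $B\Subset N$ centered at $x_0$, on which $Y$ is $L$-Lipschitz and $\rho\ge\rho_0>0$. Suppose that $B(x_i,r/L)$, $1\le i\le J$, are disjoint balls in $B$, and that $|Y(x_i)-q|\le r$ for some point $q$. These balls are mapped into $B(q,2r)$. Since $Y_*(m|_V)\le dx$,
\begin{equation}\label{pack}
J\le J_0:=(2L)^n/\rho_0 .
\end{equation}
In particular, the fibers of $Y|_N$ are discrete.

Let $p=Y(x_0)$. Choose a ball $B'\Subset B$ centered at $x_0$ whose closure contains no other preimage of $p$. Take $r<\operatorname{dist}(p,Y(\p B'))$ and put $W=B'\cap Y^{-1}(B(p,r))$. For $\psi\in C_0^\infty(B(p,r))$, the function $1_W\psi(Y)$ is Lipschitz and compactly supported in $N$. Therefore
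\[
0=\cE(y_j,1_W\psi(Y))=\int_W(\p_j\psi)(Y)\,dm .
\]
It follows that
\begin{equation}\label{dens}
Y_*(m|_W)=\vartheta(x_0)\,dx\quad\hbox{on }B(p,r),
\end{equation}
with a constant $0<\vartheta(x_0)\le1$. This constant is unchanged when $r$ decreases. The sets $W$ shrink to $x_0$ as $r\to0$, so it is also independent of $B'$. By (\ref{dens}), the compact set $Y(\overline{B'})$ contains $B(p,r)$. Hence $Y|_N$ is open, and its image lies in $\Omega$.

We draw three conclusions from (\ref{dens}). If $x\ne x'$ have the same image, then $\vartheta(x)+\vartheta(x')\le1$, because their sets $W$ can be taken disjoint. If $x\in W$, then $\vartheta(x)\le\vartheta(x_0)$, so $\vartheta$ is upper semicontinuous. If $Y$ is injective on $B'$, equality holds, so $\vartheta$ is locally constant off the branch set.

On $U$ we have $\vartheta=1$. By the theorem quoted above, $\vartheta=1$ off the branch set, and then everywhere by semicontinuity. Hence $Y|_N$ is injective. It is a homeomorphism onto an open set containing $U$, whose complement $K$ in $\Omega$ is compact. Now (\ref{dens}) and the area formula give $\rho=|\det DY|$ on $N$.

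It remains to show that $F$ is locally Lipschitz. Let $q,q'$ be close to $p$, and $r=|q-q'|$. The image under $F$ of the segment $[q,q']$ is a curve close to $x_0$. If its diameter is at least $2Jr/L$, it contains $J$ points at mutual distances at least $2r/L$, and (\ref{pack}) gives $J\le J_0$. Thus $|F(q)-F(q')|\le2(J_0+1)r/L$. Finally, (\ref{flat}) reads $\sigma=|\det DY|\,DY^{-1}DY^{-T}$. Together with the formula for $\rho$, this is $(\sigma,\rho)=F_*(I,1)$. \proofbox

\begin{theorem}\label{coat}
Let $N$ be a regular region of a medium. The following statements are equivalent.
\begin{enumerate}
\item The medium is invisible at all frequencies, and its hidden region is $\Omega\setminus N$.
\item There are a compact null set $K\subset\Omega\setminus U$ and a locally bi-Lipschitz homeomorphism $F:\Omega\setminus K\to N$, equal to the identity on $U$, such that $(\sigma,\rho)=F_*(I,1)$ on $N$ and
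\begin{equation}\label{class}
1_N\in\cH,\qquad\{u\circ F:\ u\in\cH\}=H^1(\Omega).
\end{equation}
\end{enumerate}
\end{theorem}

\pf Assume 1, and take $F$ and $K$ from Proposition \ref{homeo}. Then $|\Omega\setminus K|=m(N)=m(V)=|\Omega|$, so $K$ is null. We have $T^*u=u\circ F$, and (\ref{class}) follows from $TH^1(\Omega)\subset\cH$, $T^*\cH\subset H^1(\Omega)$ and $T^*T=I$.

Conversely, assume 2. By (H2) with $\Phi(t)=\sin^2(\pi t/2)$, the function $1_N$ has zero gradient. So $V=N$ by Lemma \ref{hidden}. By (\ref{class}), there are $y_j\in\cH^V$ with $y_j\circ F=x_j$. They satisfy (\ref{flat}). For $v\in\cH_0$ we have $v\circ F\in H_0^1(\Omega)$, so $\cE(y_j,v)=\int_\Omega\p_j(v\circ F)\,dx=0$. Theorem \ref{main} now applies. \proofbox

Suppose that $\cH$ contains the extension by zero of every finite energy function on $N$, as it does in \cite{GKLU}. Then (\ref{class}) says exactly that $K$ is removable, that is, $H^1(\Omega\setminus K)=H^1(\Omega)$. If $K$ has zero $H^1$-capacity, (\ref{class}) needs no assumption on $\cH$ or on the contents of the cloak. This holds over any background.

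\begin{proposition}\label{direct}
Let $\sigma_0^{\pm1},\rho_0^{\pm1}$ be bounded on $\Omega$, and let $K\subset\Omega\setminus U$ be a compact set of zero capacity. Let $F$ be a locally bi-Lipschitz homeomorphism of $\Omega\setminus K$ onto a regular region $N$ of a medium, equal to the identity on $U$, with $(\sigma,\rho)=F_*(\sigma_0,\rho_0)$ on $N$. Then (\ref{class}) holds and $V=N$.

Moreover, for any $k\ge0$ and $f\in L^2(\Omega,m)$, a function $u\in\cH$ is a finite energy solution if and only if $u\circ F$ solves the equation for $(\sigma_0,\rho_0)$ in $\Omega$ with source $f\circ F$, and $Q_{k^2}(u,v)+(f,v)=0$ for all $v\in1_D\cH$.
\end{proposition}

\pf Since $K$ has zero capacity, it is null and removable, and the functions vanishing near $K$ are dense in $H^1(\Omega)$. Removability gives $u\circ F\in H^1(\Omega)$ for $u\in\cH$. If $\phi\in H^1(\Omega)$ vanishes near $K$, then $1_N\,\phi\circ F^{-1}\in\cH$, by (H3) and the regularity of $N$. By (H1), the same is true of every $\phi\in H^1(\Omega)$, including $\phi=1$. This proves (\ref{class}), and $V=N$ as before. The last assertion follows by splitting test functions into their parts on $N$ and $D$. \proofbox

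For $K=\{0\}$, the problem on $D$ is the Neumann problem in the case of the single coating, and the equation on a closed manifold in the case of the double coating. We thus recover Theorems 3.5 and 3.8 of \cite{GKLU}.

\begin{corollary}\label{cor}
Let a medium satisfy one of the conditions of Theorem \ref{main}, and let $N$ be a regular region.

(i) If $N=\Omega$, then $(\sigma,\rho)=F_*(I,1)$ for a bi-Lipschitz homeomorphism $F$ of $\Omega$ equal to the identity on $U$.

(ii) If $\sigma$ is scalar on $N$, then $(\sigma,\rho)=(I,1)$ on $N$. If also $V=N$, then $|D|=0$.

(iii) Suppose that $V=N$, $|D|>0$, and $\cH$ contains every finite energy function on $N$. Then the maximal wave speed $c=(\|\sigma\|/\rho)^{1/2}$ satisfies $\int_Nc^n\,dm=\infty$.
\end{corollary}

\pf In (i), $Y$ is proper, so its image is open and closed in $\Omega$, and $K=\emptyset$. In (ii), $Y$ is $1$-quasiconformal on $N$ by (\ref{flat}). It is therefore real analytic, by Weyl's lemma if $n=2$ and by Liouville's theorem \cite{Ge} if $n\ge3$. Being the identity on $U$, it is the identity on $N$. If $V=N$, then $|N|=m(V)=|\Omega|$.

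In (iii), $\int_Nc^n\,dm=\int_{\Omega\setminus K}\|DF\|^n\,dx$. If this is finite, removability gives $F\in W^{1,n}(\Omega)$. As $F$ preserves orientation and is the identity on $U$, we get $|N|=\int_\Omega\det DF\,dx=|\Omega|$, a contradiction. \proofbox

The exponent in (iii) is sharp. For the blow-up used in \cite{GKLU}, $\|DF(x)\|\le C/|x|$, so $\int_Nc^p\,dm<\infty$ for all $p<n$.

\section{Maxwell's equations}

\subsection{Definitions and the density of modes}

Let $n=3$, and consider
\[
\nabla\times E=ik\mu H,\qquad\nabla\times H=-ik\e E
\]
on an open set $N\subset\Omega$ containing a collar of $\p\Omega$. The matrices $\e,\mu$ are real, symmetric and positive. We call $(\e,\mu)$ \emph{invisible} if, for every $k>0$, all Cauchy data $(\nu\times E,\nu\times H)|_{\p\Omega}$ of empty space are attained by distributional solutions on $N$ with $\int_N(\e E\cdot\bar E+\mu H\cdot\bar H)\,dx<\infty$. No condition is imposed at the inner boundary of $N$. So this is implied by invisibility in the sense of \cite{GKLU}, with or without a lining.

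Let $\omega_1^2,\omega_2^2$ be the nonzero eigenvalues of $E\mapsto-\e^{-1}\big(\xi\times\mu^{-1}(\xi\times E)\big)$, with $\omega_j>0$. Set
\[
\cW(\e,\mu)=\tfrac12\langle\omega_1^{-3}+\omega_2^{-3}\rangle,
\]
where $\langle\cdot\rangle$ is the mean over $|\xi|=1$. This is proportional to the sum of the volumes of the sets $\{\xi:\omega_j\le1\}$. It transforms as a density and is symmetric in $\e$ and $\mu$.

We use two known results. If $\e^{\pm1},\mu^{\pm1}$ are bounded and measurable on $\Omega$, the number of eigenfrequencies in $(0,k)$ for the condition $\nu\times E|_{\p\Omega}=0$ is asymptotic to
\begin{equation}\label{law}
\frac{k^3}{3\pi^2}\int_\Omega\cW(\e,\mu)\,dx,\qquad k\to\infty;
\end{equation}
see \cite{BF,ABF}. If $\e,\mu$ are locally Lipschitz on a connected open set, a solution which vanishes on a nonempty open subset vanishes identically \cite{NW}.

\begin{lemma}\label{ineq}
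Let $P$ be a real $3\times3$ matrix with determinant $d>0$ and singular values $a_1,a_2,a_3$. Put $\cW(P)=\cW(I,d(P^TP)^{-1})$. Then
\[
\cW(P)\ge\frac3{16}\sum_i\Big(a_i+\frac d{a_i}\Big)-\frac1{16}(1+d),
\]
with equality only if $a_1=a_2=a_3=1$.
\end{lemma}

\pf We may take $P$ diagonal. Let $\ell_i=\log a_i-\frac13\log d$ and $M=\max_i|\ell_i|$. First we prove that
\begin{equation}\label{low}
d^{-1/2}\cW(P)\ge\cosh(3M/2).
\end{equation}
Changing variables by $P$ and exchanging $\e$ and $\mu$ gives $\cW(P)=d\,\cW(P^{-1})$. So (\ref{low}) is invariant under $P\mapsto P^{-1}$, and we may assume $M=\ell_1$.

We have $\omega_j^2=s_j^2/d$, where $s_1,s_2$ are the singular values of $P|_{\xi^\perp}$. By convexity, $s_1^{-3}+s_2^{-3}\ge|Pp|^{-3}+|Pq|^{-3}$ for every orthonormal basis $p,q$ of $\xi^\perp$. Write $\xi=(u,\sqrt{1-u^2}\cos\phi,\sqrt{1-u^2}\sin\phi)$, and choose
\[
p=(0,-\sin\phi,\cos\phi),\qquad q=(\sqrt{1-u^2},-u\cos\phi,-u\sin\phi).
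\]
With $\beta(\phi)^2=a_2^2\cos^2\phi+a_3^2\sin^2\phi$, we have $|Pp|=\beta(\phi+\pi/2)$, and
\[
\int_0^1|Pq|^{-3}du=\int_0^1\big(a_1^2(1-u^2)+\beta^2u^2\big)^{-3/2}du=\frac1{a_1^2\beta}.
\]
Let $X=\sqrt{a_2a_3}/\beta$ and $t=a_1/\sqrt{a_2a_3}=e^{3M/2}\ge1$. Then $\langle X^2\rangle=1$, so $\langle X^3\rangle\ge1$ and $\langle X^3+X\rangle\ge2$. Therefore
\[
2d^{-1/2}\cW(P)\ge t\langle X^3\rangle+t^{-1}\langle X\rangle
=(t-t^{-1})\langle X^3\rangle+t^{-1}\langle X^3+X\rangle\ge t+t^{-1},
\]
which is (\ref{low}).

Next let $s=\frac16\log d$. The right side of the asserted inequality, divided by $d^{1/2}$, is
\[
\tfrac38\sum_i\cosh(s-\ell_i)-\tfrac18\cosh3s .
\]
This is convex in $\ell$. On the hexagon $\{\sum\ell_i=0,\ |\ell_i|\le M\}$ it is largest at the vertices, which are the permutations of $(M,-M,0)$. With $\alpha=\cosh s$ and $\gamma=\cosh(M/2)$, its value there is
\[
\tfrac32\alpha\gamma^2-\tfrac12\alpha^3\le\gamma^3\le4\gamma^3-3\gamma=\cosh(3M/2).
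\]
The first inequality is that of the arithmetic and geometric means. Equality throughout forces $\alpha=\gamma=1$, that is, $d=1$ and $M=0$. \proofbox

\subsection{The two transformations must coincide}

\begin{theorem}\label{max}
Let $K$ be empty or $\{0\}$. Let $F,G:\overline\Omega\setminus K\to N\cup\p\Omega$ be smooth diffeomorphisms fixing $\p\Omega$ pointwise, such that $\Psi=G^{-1}\circ F$ is bi-Lipschitz. If the pair $(\e,\mu)=(F_*I,G_*I)$ on $N$ is invisible, then $F=G$.
\end{theorem}

\pf Put $P=D\Psi$ and $d=\det P>0$. Pulling back by $F$ turns finite energy solutions on $N$ into $L^2$ solutions on $\Omega\setminus K$ for the uniformly elliptic pair $(I,d(P^TP)^{-1})$, with the same Cauchy data. No nonzero distribution in $H^{-1}$ is supported at a point, so these are solutions on all of $\Omega$, as in \cite[\S5]{GKLU}. Thus this pair is invisible on $\Omega$.

Let $j(k)$ be the dimension of its space of solutions $(E,H)$ with $\nu\times E|_{\p\Omega}=0$. Extend the parameters smoothly across $\p\Omega$. If also $\nu\times H|_{\p\Omega}=0$, then the extension of $(E,H)$ by zero is a solution, and vanishes by unique continuation. So the traces $\nu\times H$ form a space of dimension $j(k)$. By Green's formula, $\int_{\p\Omega}(\nu\times E')\cdot H\,dS=0$ for every solution $(E',H')$. The attainable traces $\nu\times E'$ therefore have codimension at least $j(k)$. They include those attainable in empty space, which have codimension $j^e(k)$ by the Fredholm alternative. Hence $j(k)\le j^e(k)$ for all $k>0$, and (\ref{law}) gives
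\[
\int_\Omega\cW(P)\,dx\le|\Omega| .
\]
On the other hand, $\Psi$ is Lipschitz and fixes $\p\Omega$, so the minors of $P$ have the same integrals as those of $I$:
\[
\int_\Omega\operatorname{tr}P\,dx=\int_\Omega\operatorname{tr}\operatorname{cof}P\,dx=3|\Omega|,\qquad\int_\Omega d\,dx=|\Omega| .
\]
Since $\operatorname{tr}P\le\sum a_i$ and $\operatorname{tr}\operatorname{cof}P\le\sum d/a_i$, Lemma \ref{ineq} gives $\int_\Omega\cW(P)\,dx\ge|\Omega|$. So equality holds a.e.\ in all these inequalities. Thus $P$ is orthogonal with trace $3$, which means $P=I$. Hence $\Psi$ is the identity. \proofbox

The preprint \cite{O1} proves the following. Two smooth metrics on a compact connected manifold with boundary, of dimension at least three, whose harmonic extensions have the same Dirichlet energies, are isometric by a diffeomorphism fixing the boundary pointwise.

\begin{corollary}\label{maxcor}
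Assume this result of \cite{O1}. Let $\e,\mu$ be smooth and positive on $\overline\Omega$, and equal to $I$ near $\p\Omega$. Then $(\e,\mu)$ is invisible if and only if $\e=\mu=F_*I$ for a diffeomorphism $F$ of $\overline\Omega$ fixing $\p\Omega$ pointwise.
\end{corollary}

\pf Sufficiency is the change of variables. For necessity, let $u\in C^\infty(\overline\Omega)$ be harmonic, and let $\tilde u$ solve $\nabla\cdot\e\nabla\tilde u=0$ with the same boundary values. For small $k$, there is a unique solution with $\nu\times E=\nu\times\nabla u$ on $\p\Omega$. It has the form $E=\nabla\tilde u+w$, where
\[
\nabla\times\mu^{-1}\nabla\times w-k^2\e w=k^2\e\nabla\tilde u,\qquad\nabla\cdot\e w=0,\qquad\nu\times w|_{\p\Omega}=0 .
\]
Fields satisfying the last two conditions obey $\|w\|_{L^2}\le C\|\nabla\times w\|_{L^2}$, so $w\to0$ in $L^2$ as $k\to0$. For smooth $\phi$,
\[
-ik\int_\Omega\e E\cdot\nabla\phi\,dx=\int_{\p\Omega}(\nu\times H)\cdot\nabla\phi\,dS
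\]
depends only on the Cauchy data. Comparing with empty space and letting $k\to0$, we get $\int\e\nabla\tilde u\cdot\nabla\phi\,dx=\int\nabla u\cdot\nabla\phi\,dx$. Thus the metric $(\det\e)\e^{-1}$ has the Euclidean Dirichlet energies, and $\e=F_*I$ by \cite{O1}. The substitution $(E,H)\mapsto(H,-E)$ exchanges $\e$ and $\mu$, so likewise $\mu=G_*I$. Theorem \ref{max} gives $F=G$. \proofbox

\section{Appendix: Simple background metrics}

We return to the Helmholtz equation. Let $g$ be a smooth \emph{simple} metric on $\overline\Omega$: the boundary is strictly convex, and the exponential map at each point is a diffeomorphism from its domain onto $\overline\Omega$. We now let the medium agree on $U$ with $g$, rather than with $(I,1)$. This does not affect \S3.1 or the proof of (\ref{weyl}). The superscript $g$ refers to the background.

Plane waves are no longer available. We combine positivity with the approximate controllability used in the boundary control method \cite{Ta,KKL}. It states that if $S\subset\p\Omega$ is open and $t_0>0$, then the waves of $g$ produced by Dirichlet data in $C_0^\infty((-t_0,0)\times S)$ have values at time $0$ that are dense in $L^2(\{d_g(\cdot,S)<t_0\})$.

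\begin{theorem}\label{simple}
The following statements are equivalent.
\begin{enumerate}
\item $\cC_0^k=\cC_0^{k,g}$ for all $k\ge0$.
\item This holds for all $k$ in a set of positive measure.
\item There is a measurable map $Y:V\to\overline\Omega$, equal to the identity on $U$, such that $Tu=1_V\,u\circ Y$ is an isometry of $L^2(\Omega,dV_g)$ into $L^2(\Omega,m)$, $TH^1(\Omega)\subset\cH$, $T^*\cH\subset H^1(\Omega)$, and $Q_z(T\phi,v)=Q_z^g(\phi,T^*v)$ for all $\phi\in H^1(\Omega)$, $v\in\cH$, $z\in\mathbb C$.
\end{enumerate}
Moreover, in this case the restriction of $Y$ to any regular region is a locally bi-Lipschitz homeomorphism onto an open set, and the medium there is the push-forward of $g$ by its inverse.
\end{theorem}

\pf That 3 implies 1 follows as in Theorem \ref{main}, and 1 implies 2. Assume 2.

\emph{Construction of $T$.} For $z<0$ and real $h$, let $u_{z,h}\in H^1(\Omega)$ and $\tilde u_{z,h}\in\cH^V$ be the solutions with trace $h$ for $g$ and for the medium. By (\ref{weyl}) and polarization, they have the same Cauchy data. These data give both $Q_z$ and $Q_{z'}$ on a pair of solutions with parameters $z,z'$. If $z\ne z'$, they therefore determine $\cE$ and $(\cdot,\cdot)$ on that pair, and by continuity also if $z=z'$. So $T:u_{z,h}\mapsto\tilde u_{z,h}$ preserves both forms.

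The $u_{z,h}$ span a dense subspace of $H^1(\Omega)$. Indeed, let $\phi$ be $Q^g_{-1}$-orthogonal to them. Taking $z=-1$ shows that $\phi$ has zero trace, and the other values of $z$ then show that $\phi$ is $L^2$-orthogonal to all $u_{z,h}$. So $(A^g-z)^{-1}\phi$ has zero normal derivative for all $z<0$. Every Dirichlet eigencomponent of $\phi$ then has zero Cauchy data, and vanishes by unique continuation.

Thus $T$ extends to an isometry on $L^2$ and on $H^1$. Unique continuation in $U$ gives $T\phi=\phi$ there. Letting $z\uparrow0$ with $h=1$, and using $\ker A=0$, gives $T1=1_V$.

Define $T':\cH\to H^1(\Omega)$ by $Q_{-1}(T\phi,v)=Q^g_{-1}(\phi,T'v)$. Taking $\phi=u_{-1,h}$ shows that $T'v$ and $v$ have the same trace. Hence $Q_z(Tu_{z,h},v)=Q_z^g(u_{z,h},T'v)$. Subtracting the two identities and using density gives $T'=T^*$, and with it the identity in statement 3.

\emph{$T$ preserves disjoint supports.} Extend $g$ to a slightly larger simple manifold, and let $b$ be the distance from a point outside $\overline\Omega$. Then $b$ is smooth on $\overline\Omega$, $|db|_g=1$, and its gradient lines are geodesics which cross $\overline\Omega$ from boundary to boundary. Fix $s\in\R$ and $\delta>0$, and put $\tau_1=s-\delta-b$, $\tau_2=b-s-\delta$.

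Let $w_i(t)$ be a wave of $g$, vanishing for $t\ll0$, with real Dirichlet data $f_i\in C_0^\infty(\R\times\p\Omega)$ supported in $\{t>-\tau_i\}$. It is bounded in $L^2$. Its Laplace transform is $\hat w_i(\lambda)=u_{-\lambda^2,\hat f_i(\lambda)}$, and $|\hat f_i(\lambda)|\le Ce^{\lambda\tau_i}$. Let $v_i$ be the solution for $g$ with $z=-\lambda^2$ and trace $e^{\lambda\tau_i}$. If $\lambda>C_0=\|\Delta_gb\|_\infty$, then $e^{(\lambda-C_0)\tau_i}$ is a supersolution, so $0\le v_i\le Ce^{\lambda\tau_i}$. The maximum principle holds in the medium for $z<0$, as one sees by testing with negative parts. It gives $|T\hat w_i(\lambda)|\le C\,Tv_i$. Therefore
\[
\int|T\hat w_1(\lambda)\,T\hat w_2(\lambda)|\,dm\le C(Tv_1,Tv_2)=C\int v_1v_2\,dV_g\le Ce^{-2\delta\lambda}.
\]
The product on the left is the Laplace transform of the time convolution $Tw_1*Tw_2$. This is a continuous $L^1(m)$-valued function of at most linear growth which vanishes for $t\ll0$. By the Phragm\'en--Lindel\"of and Paley--Wiener theorems, it vanishes for $t<2\delta$. For a.e.\ $x$ the functions $t\mapsto Tw_i(t)(x)$ are continuous. By Titchmarsh's convolution theorem, the lower ends of their supports add up to at least $2\delta$. Hence
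\[
Tw_1(0)\,Tw_2(0)=0\quad\hbox{a.e.}
\]
If $b(x)<s-\delta$, the gradient line through $x$ leads back to a point $x'\in\p\Omega$ with $d_g(x,x')<\tau_1(x')$. By controllability, the closure of the space of all $w_1(0)$ contains $L^2(\{b<s-\delta\})$. Following the gradient lines forward, the closure of the space of all $w_2(0)$ contains $L^2(\{b>s+\delta\})$. Let $\delta\to0$. With $\chi=1_{\{b<s\}}$, we obtain
\[
T(\chi\phi)\,T((1-\chi)\phi')=0,\qquad\phi,\phi'\in L^2(\Omega).
\]

\emph{$T$ is a composition.} Since $T\chi+T(1-\chi)=1_V$, the last identity shows that $T\chi$ is an indicator function, and that $T(\chi\phi)=T\chi\,T\phi$ for all $\phi$. The sets whose indicators have these two properties form a $\sigma$-algebra. It contains all the sets $\{b<s\}$. Countably many of the functions $b$ separate the points of $\overline\Omega$, so it contains all Borel sets. Hence $T$ is a multiplicative contraction on $L^\infty$. With $Y=(Tx_1,\dots,Tx_n)$ we get $T\phi=1_V\,\phi\circ Y$ for polynomials $\phi$, and then for all $\phi\in L^2$. This proves 3.

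\emph{Regular regions.} For smooth $\phi$ and $v\in\cH_0$, statement 3 gives $\cE(T\phi,v)=-(T\Delta_g\phi,v)$. Applying this to $\phi$, $\psi$ and $\phi\psi$, and using the product rule, we find $\Gamma(T\phi,T\psi)=T\langle d\phi,d\psi\rangle_g$. This replaces (\ref{flat}). Now repeat the proof of Proposition \ref{homeo}, with $dV_g$ in place of $dx$. Only (\ref{dens}) needs a new argument. Taking $v=1_W\psi(Y)$ shows that $Y_*(m|_W)$ annihilates $\operatorname{div}_g(\psi\nabla_g\phi)$. Every vector field compactly supported in $B(p,r)$ is a sum of fields $\psi\nabla_g\phi$, so this measure is a constant multiple of $dV_g$. \proofbox

\begin{thebibliography}{DEHKN}
\small
\bibitem[ABF]{ABF} A. B. Alekseev, M. Sh. Birman and N. D. Filonov, Spectrum asymptotics for one ``nonsmooth'' variational problem with solvable constraint, St. Petersburg Math. J. 18 (2007), 681--697.
\bibitem[AKKLT]{AKKLT} M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas and M. Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, Invent. Math. 158 (2004), 261--321.
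\bibitem[AL]{AL} S. Arridge and W. Lionheart, Nonuniqueness in diffusion-based optical tomography, Opt. Lett. 23 (1998), 882--884.
\bibitem[ALP]{ALP} K. Astala, M. Lassas and L. P\"aiv\"arinta, The borderlands of invisibility and visibility in Calder\'on's inverse problem, Anal. PDE 9 (2016), 43--98.
\bibitem[BK]{BK} M. Belishev and Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), Comm. PDE 17 (1992), 767--804.
\bibitem[BF]{BF} M. Sh. Birman and N. Filonov, Weyl asymptotics of the spectrum of the Maxwell operator with non-smooth coefficients in Lipschitz domains, Amer. Math. Soc. Transl. Ser. 2, 220 (2007), 27--44.
\bibitem[CJLT]{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, Revisiting the borderline between visibility and invisibility in the Calder\'on problem, arXiv:2612.17170.
\bibitem[COV]{COV} C. Conca, R. Orive and M. Vanninathan, On Burnett coefficients in periodic media, J. Math. Phys. 47 (2006), 032902.
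\bibitem[DEHKN]{DEHKN} T. Daud\'e, A. Enciso, B. Helffer, N. Kamran and F. Nicoleau, A sharp regularity threshold for uniqueness in Riemannian Calder\'on-type problems, arXiv:2605.21705.
\bibitem[Ge]{Ge} F. W. Gehring, Rings and quasiconformal mappings in space, Trans. Amer. Math. Soc. 103 (1962), 353--393.
\bibitem[GKLU]{GKLU} A. Greenleaf, Y. Kurylev, M. Lassas and G. Uhlmann, Full-wave invisibility of active devices at all frequencies, Comm. Math. Phys. 275 (2007), 749--789.
\bibitem[GLU]{GLU} A. Greenleaf, M. Lassas and G. Uhlmann, On nonuniqueness for Calder\'on's inverse problem, Math. Res. Lett. 10 (2003), 685--693.
\bibitem[HL]{HL} U. Hetmaniuk and H. Liu, On three dimensional active acoustic cloaking devices and their simulation, SIAM J. Appl. Math. 70 (2010), 2996--3021.
\bibitem[HoL]{HoL} S. Honda and J. Lu, Gel'fand's inverse problem under Ricci curvature bounds, arXiv:2602.14527.
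\bibitem[KKL]{KKL} A. Katchalov, Y. Kurylev and M. Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.
\bibitem[KOVW]{KOVW} R. Kohn, D. Onofrei, M. Vogelius and M. Weinstein, Cloaking via change of variables for the Helmholtz equation, Comm. Pure Appl. Math. 63 (2010), 973--1016.
\bibitem[KLS]{KLS} Y. Kurylev, M. Lassas and E. Somersalo, Maxwell's equations with a polarization independent wave velocity: direct and inverse problems, J. Math. Pures Appl. 86 (2006), 237--270.
\bibitem[Le]{Le} U. Leonhardt, Optical conformal mapping, Science 312 (2006), 1777--1780.
\bibitem[LZ]{LZ} H. Liu and T. Zhou, Two dimensional invisibility cloaking via transformation optics, arXiv:1006.1168.
\bibitem[Na]{Na} A. Nachman, Reconstructions from boundary measurements, Ann. of Math. 128 (1988), 531--576.
\bibitem[Ng]{Ng} H.-M. Nguyen, Approximate cloaking for the Helmholtz equation via transformation optics and consequences for perfect cloaking, Comm. Pure Appl. Math. 65 (2012), 155--186.
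\bibitem[NW]{NW} T. Nguyen and J.-N. Wang, Quantitative uniqueness estimate for the Maxwell system with Lipschitz anisotropic media, Proc. Amer. Math. Soc. 140 (2012), 595--605.
\bibitem[ORS]{ORS} L. Oksanen, Rakesh and M. Salo, Rigidity in fixed angle inverse scattering for Riemannian metrics, arXiv:2410.06864.
\bibitem[O1]{O1} OpenAI, Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch, preprint, September 2026, github.com/openai/math.
\bibitem[O2]{O2} OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, September 2026, github.com/openai/math.
\bibitem[PSS]{PSS} J. B. Pendry, D. Schurig and D. R. Smith, Controlling electromagnetic fields, Science 312 (2006), 1780--1782.
\bibitem[SLXHC]{SLXHC} M. M. Sadeghi, S. Li, L. Xu, B. Hou and H. Chen, Transformation optics with Fabry--P\'erot resonances, Sci. Rep. 5 (2015), 8680.
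\bibitem[Ta]{Ta} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. PDE 20 (1995), 855--884.
\bibitem[Va]{Va} J. V\"ais\"al\"a, Discrete open mappings on manifolds, Ann. Acad. Sci. Fenn. Ser. A I 392 (1966).
\bibitem[We]{We} R. Weder, A rigorous analysis of high order electromagnetic invisibility cloaks, J. Phys. A 41 (2008), 065207.
\end{thebibliography}
\end{document}
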